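\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,url}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Afu}{\mathbb{A}^{\!1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\gE}{\mathfrak{E}}
\newcommand{\bR}{\boldsymbol{R}}
\newcommand{\bme}{\boldsymbol{e}}
\DeclareMathOperator{\Ad}{Ad}
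\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\MS}{SS}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[equation]{Remarks}
\newtheorem{example}[equation]{Example}

\begin{document}
\title[Flag varieties and tameness of their mirrors]{Quantum cohomology of flag varieties and~tameness~of~their~mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Rietsch's mirror superpotential of a flag variety of any Lie type is cohomologically tame and M-tame, for every nonzero value of the quantum parameters. Hodge theory therefore attaches to it a canonical Frobenius manifold. We show that this Frobenius manifold, with its metric, is the big quantum cohomology of the flag variety. We also obtain the equalities of Hodge numbers conjectured by Katzarkov, Kontsevich and Pantev for all these mirror pairs.
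\end{abstract}

\maketitle

\section*{Introduction}
Mirror symmetry holds for the projective space in a very strong form. The Laurent polynomial $u_1+\cdots+u_n+1/u_1\cdots u_n$ is \emph{tame}: it has no critical point at infinity. Hodge theory then produces a Frobenius manifold from this function alone \cite{DS}, and the result is the big quantum cohomology of $\PP^n$ \cite{Bar}.

Kim and Sabbah \cite{KiS} looked for the same statement for Grassmannians. Their candidate mirror is a function on a singular variety, with coefficients in a rank-one local system. They computed its Gauss-Manin system, and left open the construction of the flat structure and the metric by Hodge theory, as well as that of a suitable deformation.

Rietsch \cite{Rie} attached to any flag variety $X$, and to any value $q$ of the quantum parameters, a function $f$ on a smooth affine variety $U$ of the same dimension as $X$. After the minuscule case had been treated in \cite{LT}, Chow \cite{Chow} identified the Brieskorn lattice of $f$ with the small quantum $D$-module of $X$. This isomorphism is extended to a formal unfolding in \cite{HLYZZ}, where the convergence of the mirror map and the compatibility with pairings are left open. These results do not control the behaviour of $f$ at infinity, on which the Hodge-theoretic construction depends.

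In this article we prove, for every flag variety $X$ and every $q$, that
\begin{itemize}
\item
the function $f:U\to\Afu$ is cohomologically tame and M-tame (Theorem \ref{th:tame}),
\item
its mixed Hodge structure at infinity is of Hodge-Tate type, and its Landau-Ginzburg Hodge numbers are the Hodge numbers of $X$, as predicted in \cite{KKP} (Corollary \ref{cor:KKP}),
\item
its canonical Frobenius manifold is analytically isomorphic to the big quantum cohomology of $X$ at $q$ (Theorem \ref{th:frob}).
\end{itemize}
Thus the strong form of mirror symmetry holds for all flag varieties. Quadrics were studied from this point of view in \cite{GS,Hu}, and the irregular Hodge numbers were computed for minuscule $X$ in \cite{QSS}.

The main new step is the first one. The variety $U$ is closed in a semisimple group, and we measure a covector on this group by its left and its right translates simultaneously. We show, using Kostant's slice, that the resulting norm of $df$ tends to infinity at infinity on $U$. No coordinates on $U$ and no description of its boundary are needed.

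Section \ref{sec:general} recalls the construction of the Frobenius manifold of a tame function. Section \ref{sec:tame}, which makes no use of quantum cohomology, contains the proof of tameness. In Section \ref{sec:hodge} we combine it with Chow's theorem to compute the Hodge-theoretic invariants of $f$, following the model of the toric case \cite{RS,Sab18}. The two Frobenius manifolds are compared in Section \ref{sec:frob}. There we pass from small to big quantum cohomology through equivariant parameters, an idea taken from \cite{Iri,CKS,HLYZZ}, and we return at the end to the Grassmannian.

\section{The Frobenius manifold of a tame function}\label{sec:general}
In this section, $f:U\to\Afu$ is a regular function on a smooth connected complex affine variety of dimension $n$. All the results recalled here are known.

\subsection{Tame functions}

\begin{definition}[\cite{Sab06,NZ,NS}]\mbox{}
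\begin{enumerate}
\item
The function $f$ is \emph{cohomologically tame} if there are a dense open embedding $j:U\hookrightarrow\overline U$ and a projective morphism $\overline f:\overline U\to\Afu$ extending $f$ such that, for every $c\in\CC$, the complex of vanishing cycles $\phi_{\overline f-c}\bR j_*\QQ_U$ is supported on a finite subset of $U$.
\item
It is \emph{M-tame} if there is a closed embedding $U\subset\CC^m$ with the following property: for every $c>0$, if $|f(u)|\leq c$ and $\|u\|$ is large enough, the fibre of $f$ through $u$ is smooth at $u$ and transverse there to the sphere of radius~$\|u\|$.
\end{enumerate}
We call $f$ \emph{tame} if it has both properties.
\end{definition}

For the rest of this section $f$ is tame. Its Jacobian algebra $\Jac(f)$ then has finite dimension $\mu$.

\subsection{Hodge theory of the Brieskorn lattice}\label{subsec:brieskorn}
Set $z=\zeta^{-1}$. The Brieskorn lattice and the Gauss-Manin system are
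\[
G_{f,0}=\Omega^n(U)[\zeta]\big/(\zeta d-df\wedge)\Omega^{n-1}(U)[\zeta],\qquad G_f=G_{f,0}[z].
\]
The connection is determined by $\zeta^2\partial_\zeta[\eta]=[f\eta]$ for $\eta\in\Omega^n(U)$. The $\CC[\zeta]$-module $G_{f,0}$ is free of rank $\mu$, and $G_f$ has a regular singularity at $z=0$.

The $V$-filtration of $G_f$ is the unique increasing filtration by $\CC[z]$-lattices $V_\alpha$, stable under $z\partial_z$, such that $zV_\alpha=V_{\alpha-1}$ and $z\partial_z+\alpha$ is nilpotent on $\gr^V_\alpha G_f$. The multiplicity of $\alpha$ in the \emph{spectrum at infinity} is $\nu_\alpha=\dim\gr^V_\alpha(G_{f,0}/\zeta G_{f,0})$. We will only meet the case where the filtration jumps at integers, and we state \eqref{H2} and \eqref{H3} below in that case.

\begin{enumerate}
\item\label{H1}
The spaces $H^k(U,f^{-1}(c);\CC)$, for $|c|\gg0$, and $H^k_{\mathrm{dR}}(U,d+df)$ vanish for $k\neq n$. Up to inversion, the monodromy at infinity on $H^n(U,f^{-1}(c);\CC)$ is conjugate to the monodromy of $G_f$ (\cite{Sab06}, see also \cite[\S2]{Sab18}).
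\item\label{H2}
The space $\gr^V_0G_f$ carries a mixed Hodge structure. Its Hodge filtration $F^p$ is induced by $z^{n-p}G_{f,0}$, and its weight filtration $W$ is the monodromy filtration of $z\partial_z$ centred at $n$ (\cite[\S13]{Sab06}).
\item\label{H3}
A \emph{solution of Birkhoff's problem} is a subspace $E\subset G_{f,0}$ such that $G_{f,0}=\CC[\zeta]\otimes E$ and $\zeta^2\partial_\zeta E\subset E\oplus\zeta E$. It is determined by the filtration that the lattices $z^kE[z]$ induce on $\gr^V_0G_f$. M.~Saito's \emph{canonical solution} $E^o_f$ is the one for which $z^kE[z]$ induces $\bigoplus_{a\leq n-k}\bigoplus_bI^{a,b}$, where $I^{a,b}$ is Deligne's splitting of the mixed Hodge structure (\cite{Sai}, \cite[\S3 and App.~B]{DS}).
\item\label{H4}
For the irregular Hodge filtration of \cite{Yu,ESY}, the graded piece of index $n-\alpha$ of $H^n_{\mathrm{dR}}(U,d+df)$ has dimension $\nu_\alpha$ (\cite{SY,Sab18}).
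\end{enumerate}

\subsection{The canonical Frobenius manifold}\label{subsec:canonical}
Choose $h_1,\dots,h_\mu\in\cO(U)$ lifting a basis of $\Jac(f)$, and consider the unfolding $F=f+\sum_jy_jh_j$ over the germ $M=(\CC^\mu,0)$. For $y\neq0$, new critical points may come in from infinity. M-tameness allows one to discard them by restricting to a large ball.

In this way one obtains (\cite[\S2]{DS}) a free $\cO_M[\zeta]$-module $G_{F,0}$ restricting to $G_{f,0}$ at $y=0$. It has an integrable meromorphic connection $\nabla$ and a horizontal pairing coming from Poincar\'e duality. Each $\eta\in\Omega^n(U)[y,\zeta]$ has a class in $G_{F,0}$. This class is zero if $\eta$ is in the image of $\zeta d-dF\wedge$, where $d$ is the differential along $U$, and
\[
\nabla_{\partial_{y_j}}[\eta]=[\partial_{y_j}\eta]-z[h_j\eta].
\]
By \cite[\S3]{DS}, $E^o_f$ extends to a trivialization $G_{F,0}=\cO_M[\zeta]\otimes E^o_f$ in which
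\begin{equation}\label{eq:nabla}
\nabla=d+z\Phi+(R_\infty-zR_0)\frac{dz}{z}.
\end{equation}
Here $\Phi$ and $R_0$ do not depend on $z$, and $R_\infty$ is constant. The pairing induces a constant nondegenerate symmetric form $g$ on $E^o_f$, for which
\begin{equation}\label{eq:adjoint}
\Phi^*=\Phi,\qquad R_0^*=R_0,\qquad R_\infty+R_\infty^*=-n\id.
\end{equation}
These data form a pre-Saito structure of weight $n$ in the sense of \cite[\S1]{KiS}.

Assume that $\ker R_\infty$ is the line spanned by the class $\omega^o$ of a volume form. Then $\varphi(\xi)=-\Phi_\xi(\omega^o)$ is an isomorphism $\Theta_M\to\cO_M\otimes E^o_f$. It is the differential of a local biholomorphism $M\to(E^o_f,0)$, which gives the flat coordinates. The formulas
\begin{equation}\label{eq:frob}
\varphi(\xi\star\xi')=-\Phi_\xi\,\varphi(\xi'),\qquad\varphi(e)=\omega^o,\qquad\varphi(\gE)=R_0(\omega^o)
\end{equation}
and the metric $\varphi^*g$ make $M$ a Frobenius manifold. We call it the \emph{canonical Frobenius manifold} of $f$. Rescaling $\omega^o$ only rescales the metric.

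\subsection{Formal connections}
Let $R$ be a $\CC$-algebra which is an integral domain. We include the proofs of two standard lemmas, as we need them over such a ring.

\begin{lemma}\label{lem:frame}
Let $y$ be a finite set of variables. Let $\cG$ be a free $R[\![y,\zeta]\!]$-module of finite rank, with an integrable connection in the variables $y$ having at most a simple pole along $\zeta=0$. Every basis of $\cG_{|y=0}$ extends uniquely to a basis of $\cG$ in which the connection is $d-zC$, with $C$ independent of $\zeta$.
\end{lemma}

\begin{proof}
Let $\bme$ be any extension, and let $\bme S$ be the horizontal one. The matrix $S$ has entries in $R(\!(\zeta)\!)[\![y]\!]$ and equals $\id$ at $y=0$. Order by order in $y$, it factors uniquely as $S_+S_-$, where $S_+$ involves only nonnegative powers of $\zeta$ and $S_--\id$ only negative ones. In the basis $\bme S_+$ the connection matrix is $-dS_-\,S_-^{-1}$. It involves only negative powers of $\zeta$ and has at most a simple pole, so it has the required form. Conversely, if $\bme$ has the required property, then $S=S_-$. Uniqueness therefore follows from that of the factorization.
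\end{proof}

For a connection $d-zC$, integrability means $dC=0$ and $C\wedge C=0$. The next lemma is the uniqueness argument of Hertling and Manin \cite{HM}, in the form used in \cite{HLYZZ}.

\begin{lemma}\label{lem:unique}
Let $C=\sum_iA_idx_i+\sum_jB_jdy_j$ and $C'=\sum_iA'_idx_i+\sum_jB'_jdy_j$ be two such integrable matrices of size $\mu$ over $R[\![x,y]\!]$, and let $v\in R^\mu$. Assume that $Cv=C'v$, that $A_i=A'_i$ at $y=0$, and that $v$ is a cyclic vector for the family $(A_{i|y=0})_i$ over the fraction field of $R[\![x]\!]$. Then $C=C'$.
\end{lemma}

\begin{proof}
Choose monomials $P_1,\dots,P_\mu$ such that $\det(P_k(A)v)_k$ is nonzero at $y=0$. This determinant is not a zero divisor modulo $(y)^m$, for any $m\geq1$.

Assume that $A_i\equiv A'_i\bmod(y)^m$ for all $i$. Modulo $(y)^m$, the matrix $B_j-B'_j$ commutes with the $A_i$ and kills $v$. It thus kills every $P_k(A)v$, and so it vanishes modulo $(y)^m$. The relation $\partial_{y_j}(A_i-A'_i)=\partial_{x_i}(B_j-B'_j)$ now gives $A_i\equiv A'_i\bmod(y)^{m+1}$, and we conclude by induction.
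\end{proof}

\section{Tameness of the superpotential}\label{sec:tame}

\subsection{The superpotential}\label{subsec:mirror}
Let $\sG$ be a complex simple group of adjoint type, with opposite Borel subgroups $\sB=\sT\sN$ and $\sB_-=\sT\sN_-$. Let $\sP\supset\sB$ be a proper parabolic subgroup, and let $\sL\supset\sT$ be its Levi factor. The flag variety we have in view is $X=\sG^\vee/\sP^\vee$, for the Langlands dual groups. We set $n=\dim X$.

Lie algebras are denoted by gothic letters, and $(\ ,\ )$ is the Killing form. We write $\fg=\fr_-\oplus\fl\oplus\fr$, where $\fr$ and $\fr_-$ are the nilradicals of the Lie algebras of $\sP$ and of its opposite. We set $\sN_\sL=\sN\cap\sL$ and $\fb_\sL=\fb\cap\fl$.

Let $Y$ be a sum of nonzero root vectors, one for each negative simple root. Write $Y=Y_\sL+Y'$ with $Y_\sL\in\fl$ and $Y'\in\fr_-$. Let $\psi:\sN\to\CC$ be the additive character with differential $(Y,\cdot)$.

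Let $w=w_\sL w_0$ be the product of the longest elements of the Weyl groups of $\sL$ and~$\sG$. For every lift $\dot w\in\sG$ of $w$ we have
\begin{equation}\label{eq:w}
\Ad_{\dot w}\fb=\fb_\sL\oplus\fr_-,\qquad\sN\cap\dot w\sN\dot w^{-1}=\sN_\sL.
\end{equation}
The simple roots that $w$ keeps positive are sent onto the simple roots of $\sL$. We call $\dot w$ \emph{admissible} if $\psi(\dot w^{-1}v\dot w)=\psi(v)$ for all $v\in\sN_\sL$, or equivalently if
\begin{equation}\label{eq:admissible}
\Ad_{\dot w}Y=Y_\sL+Y''\quad\text{with }Y''\in\fr.
\end{equation}
The admissible lifts form a torsor $\cQ$ under the centre of $\sL$.

Fix $\dot w\in\cQ$. The double coset $O=\sN\dot w\sN$ is closed in $\sG$, being an orbit of a unipotent group on an affine variety. By admissibility, the formula
\[
\widetilde f(v\dot wv')=\psi(v)+\psi(v')\qquad(v,v'\in\sN)
\]
defines a regular function on $O$.

\begin{definition}[\cite{Rie,BK}]
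The \emph{mirror} of $X$ at the parameter $\dot w$ is the variety $U=O\cap\sB_-$ together with the function $f=\widetilde f_{|U}$.
\end{definition}

We follow the conventions of \cite[\S6]{LT}, from which those of \cite{Chow} are obtained by transposition. Since $\fn+\fb_-=\fg$, the intersection is transverse, and $U$ is a smooth closed subvariety of $\sG$ of dimension $n$. It is isomorphic to an open Richardson variety, hence connected.

\subsection{A compactness property}
We use the following results of Kostant (\cite[Th.~7]{Ko63}, \cite[Th.~1.2]{Ko78}). Complete $Y$ to a principal $\mathfrak{sl}_2$-triple with semisimple element in $\ft$, and let $\fs\subset\fb$ be the centralizer of the other nilpotent element. Then the maps
\begin{equation}\label{eq:kostant}
\sN\times(Y+\fs)\xrightarrow{\ \Ad\ }Y+\fb,\qquad Y+\fs\longrightarrow\fg/\!/\sG
\end{equation}
are isomorphisms. The same holds for the reductive group $\sL$, with a slice $Y_\sL+\fs_\sL\subset Y_\sL+\fb_\sL$. A sequence will be called \emph{bounded} if it stays in a compact set.

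\begin{lemma}\label{lem:compact}
Let $(A_k)$ and $(A'_k)$ be bounded sequences in $Y+\fb$, and let $u_k\in O$ satisfy $A_k=\Ad_{u_k}A'_k$. Then $(u_k)$ is bounded in $\sG$.
\end{lemma}

\begin{proof}
Write $u_k=v_k\dot wv'_k$ and set
\[
C_k=\Ad_{v_k}^{-1}A_k=\Ad_{\dot w}\Ad_{v'_k}A'_k.
\]
By \eqref{eq:w} and \eqref{eq:admissible}, $C_k$ lies in
\[
(Y+\fb)\cap\Ad_{\dot w}(Y+\fb)=Y'+(Y_\sL+\fb_\sL)+Y''.
\]
The group $\sN_\sL$ preserves this affine space and the decomposition $\fg=\fr_-\oplus\fl\oplus\fr$, so it acts on the middle term only. For $m\in\sN_\sL$, we may replace $(v_k,v'_k)$ by $(v_km^{-1},\dot w^{-1}m\dot wv'_k)$. This leaves $u_k$ unchanged and replaces $C_k$ by $\Ad_mC_k$. By Kostant's theorem for $\sL$, we can therefore assume that
\[
C_k=Y+Y''+s_k\quad\text{with }s_k\in\fs_\sL.
\]

We claim that $(s_k)$ is bounded. Let $\rho^\vee$ be the cocharacter of $\sT$ which pairs to $1$ with each simple root, and let $\CC^*$ act on $\fg$ by $\tau\cdot A=\tau\Ad_{\rho^\vee(\tau)}A$. This action fixes $Y$, preserves $\fs_\sL$, and has positive weights on $\fb$. Suppose that $(s_k)$ is unbounded. After passing to a subsequence, we find $\tau_k\to0$ such that $\tau_k\cdot s_k$ has norm one and converges to some nonzero $s\in\fs_\sL$. As $\tau_k\cdot Y''\to0$, we have $\tau_k\cdot C_k\to Y+s$. For any invariant polynomial $P$ on $\fg$, homogeneous of degree $d>0$, we get
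\[
P(Y+s)=\lim\tau_k^dP(C_k)=\lim\tau_k^dP(A_k)=0.
\]
Hence $Y+s$ is nilpotent. So is $Y_\sL+s$, which is a limit of conjugates of $Y+s$ under the centre of $\sL$. But $Y_\sL$ is the only nilpotent element of $Y_\sL+\fs_\sL$, by the second isomorphism \eqref{eq:kostant} for $\sL$. This contradiction proves the claim.

The first isomorphism \eqref{eq:kostant} shows that $\sN$ acts properly on $Y+\fb$. Since $v_k$ carries the bounded sequence $C_k$ to $A_k$, the sequence $(v_k)$ is bounded. Since $v'_k$ carries $A'_k$ to $\Ad_{\dot w}^{-1}C_k$, so is $(v'_k)$.
\end{proof}

To a covector $\eta\in T^*_u\sG$ we attach two elements $A(\eta),A'(\eta)$ of $\fg$ by
\[
\eta(\xi u)=(A(\eta),\xi),\qquad\eta(u\xi)=(A'(\eta),\xi)\qquad(\xi\in\fg).
\]
They satisfy $A(\eta)=\Ad_uA'(\eta)$. We fix a norm on $\fg$ and define the \emph{two-sided norm}
\[
|\eta|=\|A(\eta)\|+\|A'(\eta)\|.
\]

\begin{proposition}\label{prop:gradient}
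Let $u_k\in U$, and let $\eta_k\in T^*_{u_k}\sG$ restrict to $df$ on $T_{u_k}U$. If the numbers $|\eta_k|$ are bounded, then $(u_k)$ is bounded.
\end{proposition}

\begin{proof}
The linear form $d\widetilde f$ on $T_{u_k}O$ and the restriction of $\eta_k$ to $T_{u_k}\sB_-$ agree on the intersection $T_{u_k}U$ of these two spaces. They therefore have a common extension $\theta_k\in T^*_{u_k}\sG$.

For $\xi\in\fn$, the vectors $\xi u_k$ and $u_k\xi$ are tangent to $O$, and
\[
\theta_k(\xi u_k)=\theta_k(u_k\xi)=(Y,\xi).
\]
Since $\fn^\perp=\fb$, both $A(\theta_k)$ and $A'(\theta_k)$ lie in $Y+\fb$. For $\xi\in\fb_-$, the vectors $\xi u_k$ and $u_k\xi$ are tangent to $\sB_-$, because $u_k\in\sB_-$. On them $\theta_k$ takes the same values as $\eta_k$, and these are bounded. As $\fg=\fn\oplus\fb_-$, the sequences $A(\theta_k)$ and $A'(\theta_k)$ are bounded, and Lemma \ref{lem:compact} applies.
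\end{proof}

\subsection{Absence of critical points at infinity}
For polynomials, the passage from a gradient estimate to tameness is classical (see \cite{NZ,Par}). It works here because left and right translations act linearly on an ambient vector space.

\begin{theorem}\label{th:tame}
For every $\sG$, $\sP$ and $\dot w\in\cQ$, the function $f:U\to\Afu$ is cohomologically tame and M-tame.
\end{theorem}

\begin{proof}
The adjoint representation embeds $\sG$ as a closed subgroup of $\mathrm{SL}(\fg)$. Hence $U$ is closed in the vector space $\mathbb V=\End(\fg)$, on which $\sG\times\sG$ acts linearly by left and right multiplication. By Proposition \ref{prop:gradient} with $\eta_k=0$, the critical set of $f$ is compact, hence finite.

\subsubsection*{Cohomological tameness}
Let $\PP=\PP(\mathbb V\oplus\CC)$, with hyperplane at infinity $D$, and let $t$ be the coordinate on $\Afu$. The graph $\Gamma$ of $f$ is closed in $\mathbb V\times\Afu$. We take for $\overline U$ its closure in $\PP\times\Afu$, with $\overline f=t$. Let $\cF$ be the derived direct image of $\CC_\Gamma[n]$ by the affine open embedding $\mathbb V\times\Afu\hookrightarrow\PP\times\Afu$. It is a perverse sheaf.

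The complex $\phi_{t-c}\cF$ is supported at points where $dt$ belongs to the microsupport $\MS(\cF)$ (\cite[\S8.6]{KaS}). It is thus enough to show that $dt\notin\MS(\cF)$ at any point $(u_\infty,c)\in D\times\Afu$.

Assume the contrary, and let $\ell$ be an equation of $D$ in an affine chart containing $u_\infty$. By Ginsburg's theorem \cite[Th.~3.2]{Gin}, over this chart $\MS(\cF)$ is the limit, as $s\to0$, of the conormal bundle of $\Gamma$ translated by $s\,d\log\ell$. A conormal vector to $\Gamma$ at $(u,f(u))$ has the form $a\,dt-\eta$, where $\eta\in T^*_u\mathbb V$ restricts to $a\,df$ on $T_uU$. We therefore have sequences $u_k\in U$, $\eta_k\in T^*_{u_k}\mathbb V$ and $a_k,s_k\in\CC$ such that $\eta_k$ restricts to $a_kdf$ and
\[
u_k\to u_\infty,\qquad a_k\to1,\qquad s_k\to0,\qquad\eta_k-s_k\,d\log\ell\to0\ \text{ in }T^*\PP.
\]
For $\xi\in\fg$, the linear vector fields $u\mapsto\xi u$ and $u\mapsto u\xi$ extend to $\PP$ and are tangent to $D$. The values of $d\log\ell$ on them are thus bounded near $u_\infty$. It follows that $\eta_k(\xi u_k)$ and $\eta_k(u_k\xi)$ tend to $0$. Proposition \ref{prop:gradient}, applied to the restriction of $\eta_k/a_k$ to $\sG$, shows that $(u_k)$ is bounded. This contradicts $u_\infty\in D$.

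\subsubsection*{M-tameness}
Fix a Hermitian product on $\mathbb V$ and set $\vartheta=\partial\log\|u\|^2$, so that $\vartheta_u(v)=\langle v,u\rangle/\|u\|^2$. The restriction of $\vartheta$ to $\sG$ has bounded two-sided norm. Consider the semi-algebraic set
\[
S=\{u\in U\mid df=s\,\vartheta\text{ on }T_uU\text{ for some }s\in\CC\}.
\]
The function $\|u\|^2$ has finitely many critical values on $U$, so $\vartheta$ is nonzero on $T_uU$ when $\|u\|$ is large. If moreover $u\notin S$, then $df$ and $\vartheta$ are linearly independent on $T_uU$. The fibre of $f$ is then smooth at $u$ and transverse to the sphere. It remains to see that $S\cap\{|f|\leq c\}$ is bounded for every $c$.

If it is not, the curve selection lemma at infinity (\cite{NZ}) gives a path $u(\tau)$ in this set, $0<\tau<\varepsilon$, which is a convergent Laurent series with a pole of order $m>0$ at $\tau=0$. Writing $df=s(\tau)\vartheta$ on $T_{u(\tau)}U$, we get
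\[
\frac{d}{d\tau}f(u(\tau))=s(\tau)\,\frac{\langle u'(\tau),u(\tau)\rangle}{\|u(\tau)\|^2}=s(\tau)\Big(-\frac m\tau+O(1)\Big).
\]
The Laurent series $f(u(\tau))$ is bounded, hence so is its derivative. Therefore $s(\tau)\to0$, and Proposition \ref{prop:gradient}, applied to the covectors $s(\tau)\vartheta$, gives a contradiction.
\end{proof}

\section{Hodge theory of the superpotential}\label{sec:hodge}

\subsection{Chow's theorem}
Set $H=H^*(X,\CC)$, and let $H_T$ be the $\sT^\vee$-equivariant cohomology of $X$. It is a free module over $R=\CC[\ft^*]$, and we write $\lambda$ for the variable in $\ft^*$. Let $\sigma_1,\dots,\sigma_r$ be the equivariant first Chern classes of the fundamental line bundles on $X$, and let $q_1,\dots,q_r$ be the corresponding quantum parameters. The standard lifts of simple reflections and the simple roots outside $\sL$ identify $\cQ$ with the torus with coordinates $q_1,\dots,q_r$. We normalize this identification as in \cite{Chow}.

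The varieties $U$ form a family $\cU\subset\sB_-$ over $\cQ$, which is trivialized by left multiplication by the centre of $\sL$. It carries the function $f$ and Rietsch's relative volume form $\omega$. Let $\gamma:\sB_-\to\sT$ be the projection, and set
\[
f^\lambda=f-\langle\lambda,\log\gamma\rangle.
\]
This function is multivalued, but its differential is regular on $\cU$. Conjugation by $\rho^\vee$ is an action of $\CC^*$ on $\cU$ for which $f$ has degree one. We grade forms by this action, and give degree one to $\lambda$ and $\zeta$. On the side of $X$, the space $H^{2p}$ has degree~$p$, and $c_1:=c_1(X)$ equals $\sum_i(\deg q_i)\sigma_i$ in $H$.

\begin{theorem}[{Chow \cite[Th.~1.2]{Chow}, with $\hslash=-\zeta$}]\label{th:chow}
There is a graded isomorphism of $R[\zeta]\otimes\cO(\cQ)$-modules
\[
\Psi:\frac{R[\zeta]\otimes\Omega^n(\cU/\cQ)}{(\zeta d-df^\lambda\wedge)\big(R[\zeta]\otimes\Omega^{n-1}(\cU/\cQ)\big)}\longrightarrow H_T[\zeta]\otimes\cO(\cQ)
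\]
which sends $[\omega]$ to $1$ and the Gauss-Manin connection along $q_i\partial_{q_i}$ to $q_i\partial_{q_i}-z\,\sigma_i\star_q$, where $\star_q$ is the small equivariant quantum product. Modulo $\zeta$, the map $h\mapsto\Psi[h\omega]$ is a ring isomorphism from the relative Jacobian algebra of $f^\lambda$ onto the small equivariant quantum cohomology.
\end{theorem}

Let us set $\lambda=0$ and deduce the action of $\partial_\zeta$. The vector field $\cE$ generating the $\CC^*$-action on $\cU$ lifts $E=\sum_i(\deg q_i)q_i\partial_{q_i}$. On the source of $\Psi$, the grading operator is $\deg=\zeta\partial_\zeta+\cL_\cE$, and $\nabla_E=\cL_\cE-zf$. Hence $\zeta(\deg-\nabla_E)$ is the operator $\zeta^2\partial_\zeta$ of \S\ref{subsec:brieskorn}. We compute the same operator on the target and fix $q\in\cQ$. This gives an identification $G_{f,0}=H[\zeta]$ in which $[\omega]=1$ and
\begin{equation}\label{eq:quantum}
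\zeta^2\partial_\zeta\,a=c_1\star_qa+p\,\zeta a\qquad(a\in H^{2p}).
\end{equation}

\subsection{The mixed Hodge structure at infinity}
By Theorem \ref{th:tame}, the results of \S\ref{subsec:brieskorn} apply to $f$.

\begin{proposition}\label{prop:hodge}\mbox{}
\begin{enumerate}
\item
The spectrum at infinity of $f$ consists of integers, and $\nu_p=\dim H^{2p}$.
\item
There is an isomorphism $\gr^V_0G_f\simeq H$ which transforms $-z\partial_z$ into the cup product with $c_1$. The mixed Hodge structure is of Hodge-Tate type, with $I^{p,p}=H^{2(n-p)}$.
\item
The canonical solution $E^o_f$ is the subspace $H\subset H[\zeta]$. On it, $R_0=c_1\star_q$ at the origin of $M$, and $R_\infty$ acts on $H^{2p}$ as $-p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $V_\alpha=\bigoplus_{k+p\leq\alpha}\zeta^kH^{2p}\subset H[\zeta,z]$. These are $\CC[z]$-lattices, and $zV_\alpha=V_{\alpha-1}$. For $a\in H^{2p}$, Formula \eqref{eq:quantum} gives
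\[
(z\partial_z+k+p)(\zeta^ka)=-\zeta^{k-1}\,c_1\star_qa.
\]
Since $X$ is Fano, $c_1\star_qa-c_1\cup a$ lies in $\bigoplus_{j\leq p}H^{2j}$. Hence $z\partial_z+\alpha$ preserves $V_\alpha$ and induces the nilpotent operator $-z\,c_1\cup{}$ on $\gr^V_\alpha$. So $V_\bullet$ is the $V$-filtration, and the first assertion follows.

Identify $\gr^V_0G_f=\bigoplus_pz^pH^{2p}$ with $H$. The Hodge filtration can be read from its definition. The weight filtration is given by the hard Lefschetz theorem for the ample class $c_1$. We find
\[
F^p=\bigoplus_{j\leq n-p}H^{2j},\qquad W_{2p}=W_{2p+1}=\bigoplus_{j\geq n-p}H^{2j}.
\]
Thus $\gr^W_{2p}$ is of type $(p,p)$, and $I^{p,p}=F^p\cap W_{2p}=H^{2(n-p)}$.

By \eqref{eq:quantum}, $H$ is a solution of Birkhoff's problem. The lattice $z^kH[z]$ induces $\bigoplus_{j\geq k}H^{2j}=\bigoplus_{p\leq n-k}I^{p,p}$ on $\gr^V_0G_f$, so $H$ is the canonical solution. At the origin, \eqref{eq:nabla} reads $\zeta^2\partial_\zeta=R_0-\zeta R_\infty$ on $E^o_f$. Comparison with \eqref{eq:quantum} gives $R_0$ and $R_\infty$.
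\end{proof}

Katzarkov, Kontsevich and Pantev \cite{KKP} attach Hodge numbers to a Landau-Ginzburg model in several ways, and predict that they reflect those of the mirror Fano manifold. For a tame function on an affine variety (see \cite{Sab18}), the two families in question are
\begin{align*}
f^{a,b}(U,f)&=\dim\gr^a_{F_{\mathrm{irr}}}H^{a+b}_{\mathrm{dR}}(U,d+df),\\
h^{a,b}(U,f)&=\dim\gr^W_{2a}H^{a+b}(U,f^{-1}(c);\CC)\qquad(|c|\gg0).
\end{align*}
Here $F_{\mathrm{irr}}$ is the irregular Hodge filtration, and $W$ is the weight filtration of the monodromy at infinity, centred at $a+b$.

\begin{corollary}\label{cor:KKP}
For every flag variety $X$ and every $q\in\cQ$, the monodromy at infinity of $f$ is unipotent, and its logarithm is conjugate to the cup product with $c_1$. The irregular Hodge filtration jumps only at integers, and
\[
f^{a,b}(U,f)=h^{a,b}(U,f)=h^{a,n-b}(X)\quad\text{for all }a,b.
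\]
\end{corollary}

\begin{proof}
The assertions on the monodromy and on the jumps follow from Proposition \ref{prop:hodge} and from \S\ref{subsec:brieskorn}\eqref{H1} and \eqref{H4}. For $a+b\neq n$ the three numbers vanish. For $a+b=n$ the first two are equal to $\dim H^{2(n-a)}$, which is $h^{a,a}(X)$ by Poincar\'e duality.
\end{proof}

\section{Quantum cohomology as a canonical Frobenius manifold}\label{sec:frob}

\subsection{Comparison of the two structures}
By Proposition \ref{prop:hodge}, $\ker R_\infty$ is the line spanned by $\omega^o=[\omega]=1$. The assumption of \S\ref{subsec:canonical} is therefore satisfied. In particular, up to a constant, the class of Rietsch's volume form is determined by $(U,f)$.

We denote by $\star_{q,t}$ the big quantum product of $X$ at the point $t$, with Novikov variables specialized to $q$, and we use the same notation in the equivariant case. It is a well-defined formal power series in $t$, because $X$ is Fano.

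\begin{theorem}\label{th:frob}
Let $X$ be a flag variety, let $q\in\cQ$, and let $(U,f)$ be the corresponding mirror. The series $\star_{q,t}$ converges near $t=0$. For any choice of $h_1,\dots,h_\mu$, the flat coordinates $M\to(H,0)$ defined by $\omega^o$ carry the product, the unit and the Euler field of the canonical Frobenius manifold of $f$ to those of the big quantum cohomology of $X$ at $q$. They carry its metric to a nonzero constant multiple of the Poincar\'e pairing.

After rescaling $\omega^o$, the two analytic Frobenius manifolds are thus isomorphic.
\end{theorem}

\begin{proof}
The divisor classes need not generate the small quantum cohomology, so we restore the equivariant parameters.

\subsubsection*{The equivariant formal lattice}
Introduce variables $x_1,\dots,x_r$, and write $qe^x=(q_ie^{x_i})_i$. Use the trivialization of $\cU\to\cQ$ to regard the restriction $f^\lambda_{qe^x}$ of $f^\lambda$ to the fibre at $qe^x$ as a function on $U$, and set
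\[
\widetilde F=f^\lambda_{qe^x}+\sum_jy_jh_j.
\]
Let $\cG$ be the cohomology in degree $n$ of the complex
\[
\big((R\otimes\Omega^\bullet(U))[\![x,y,\zeta]\!],\ \zeta d-d\widetilde F\wedge\big).
\]
It has the integrable connection induced by $\nabla_\partial=\partial-z\,\partial\widetilde F$, for $\partial=\partial_{x_i},\partial_{y_j}$.

Modulo $(x,y,\zeta)$, this complex is the Koszul complex of $df^\lambda$ on $U\times\ft^*$. By Theorem \ref{th:chow}, its top cohomology is the free $R$-module $H_T$. The zero scheme of $df^\lambda$ is thus finite over $\ft^*$, so it has codimension $n$, and the Koszul complex is exact in degrees less than $n$. By successive approximation, any lift of an $R$-basis of $H_T$ is a basis of $\cG$ over $R[\![x,y,\zeta]\!]$.

The restriction $\cG_{|y=0}$ is the completion of the module of Theorem \ref{th:chow}, and $\cG_{|\lambda=x=0}$ is the $(y,\zeta)$-adic completion of $G_{F,0}$. Indeed, in each case taking classes of forms gives a horizontal morphism between free modules, and it is an isomorphism modulo the formal variables.

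\subsubsection*{The product}
Apply Lemma \ref{lem:frame} to an $R$-basis of $H_T\subset\cG_{|x=y=0}$. We get a trivialization $\cG=H_T[\![x,y,\zeta]\!]$ in which $\nabla=d-zC$. By the uniqueness in that lemma, it restricts on $y=0$ to the trivialization given by $\Psi$. Since $E^o_f=H$, it also restricts on $\lambda=x=0$ to that of \eqref{eq:nabla}. Therefore
\begin{equation}\label{eq:restrictions}
C_{|y=0}=\sum_i(\sigma_i\star_{qe^x})\,dx_i,\qquad C_{|\lambda=x=0}=-\Phi.
\end{equation}
The form $C\cdot1$ is closed. Write it as $d\chi$, with $\chi\in H_T[\![x,y]\!]$ and $\chi(0)=0$. By \eqref{eq:restrictions}, we have $\chi_{|y=0}=\sum_ix_i\sigma_i$, and $\chi_{|\lambda=x=0}$ is the Taylor series of the flat coordinates of $M$.

Set $C'=d\chi\star_{q,\chi}$. The connection $d-zC'$ is the pull-back by $\chi$ of the big equivariant quantum connection, so it is integrable. We have $C'\cdot1=C\cdot1$, and the divisor axiom gives $C'_{|y=0}=C_{|y=0}$.

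It remains to check the cyclicity assumption of Lemma \ref{lem:unique}. The restrictions of the classes $\sigma_i$ separate the $\sT^\vee$-fixed points of $X$. By the localization theorem, the $\sigma_i$ generate the algebra $H_T\otimes_R\operatorname{Frac}(R)$. Choose monomials in the $\sigma_i$ forming a basis of this algebra. The determinant of the corresponding quantum monomials is an element of $R[q_1,\dots,q_r]$ with nonzero constant term. Its expansion at $qe^x$ is therefore a nonzero element of $R[\![x]\!]$, as required.

Lemma \ref{lem:unique} now gives $C=C'$. Setting $\lambda=x=0$, we obtain
\[
-\Phi_\xi=\varphi(\xi)\star_{q,\chi}.
\]
By \eqref{eq:frob}, $\star_{q,t}$ is the Taylor series of the product of $M$ in flat coordinates. In particular it converges. The units correspond, since $\varphi(e)=1$.

\subsubsection*{The Euler field}
Integrability of \eqref{eq:nabla} gives $dR_0=-\Phi+[\Phi,R_\infty]$. Since $R_\infty(1)=0$, we get $d(R_0(1))=(\id+R_\infty)\varphi$. By Proposition \ref{prop:hodge}, at the point $t=\sum_pt_p$, with $t_p\in H^{2p}$, we thus have
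\[
\varphi(\gE)=c_1+\sum_p(1-p)\,t_p.
\]
This is the Euler field of quantum cohomology.

\subsubsection*{The metric}
Both metrics are constant in flat coordinates, so we compare them at the origin. By the last relation in \eqref{eq:adjoint}, the linear form $g(1,\cdot)$ vanishes on $H^{2p}$ for $p\neq n$. It is thus equal to $\kappa\int_X$ for some $\kappa\in\CC$. By the first relation, the operators $a\star_q$ are self-adjoint for $g$. Hence
\[
g(a,b)=g(1,a\star_qb)=\kappa\int_Xa\star_qb=\kappa\int_Xa\cup b,
\]
and $\kappa\neq0$ because $g$ is nondegenerate.
\end{proof}

\subsection{The Grassmannian}

\begin{example}
Let $X=G(k,m+1)$ and $q=1$, and let $f_m=u_1+\cdots+u_m+1/u_1\cdots u_m$ be the mirror of $\PP^m$. Combine Theorem \ref{th:frob} with \cite[\S2.3]{KiS}. Up to a constant factor in the metric, the $k$-fold alternate product of the canonical Frobenius manifold of $f_m$, taken at the point $(k-1)i\pi$ of the diagonal, is the canonical Frobenius manifold of $f$.

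This alternate product therefore comes from a tame function on a smooth affine variety of dimension $k(m+1-k)$, with constant coefficients. Its flat structure is given by the weight filtration at infinity, its metric by Poincar\'e duality, and its deformation by any unfolding as in \S\ref{subsec:canonical}. These are the data sought at the end of \cite{KiS}, obtained here on $(U,f)$ in place of the symmetric product of tori.
\end{example}

\begin{remarks}\mbox{}
\begin{enumerate}
\item
Convergence of the big quantum product of $X$ near the large radius limit was proved in \cite{LLYZ} by another method. Theorem \ref{th:frob} gives convergence at every $q\in\cQ$. It also shows that the mirror map is holomorphic there, since this map is the system of flat coordinates of $M$.
\item
Corollary \ref{cor:KKP} concerns the affine model $(U,f)$. The setting of \cite{KKP} also includes a smooth log Calabi-Yau compactification on which $f$ becomes proper. The space $\overline U$ used in Theorem \ref{th:tame} is only the closure of a graph, and we do not construct a compactification of that kind.
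\end{enumerate}
\end{remarks}

\end{document}
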